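# ON THE HEIGHT OF BINARY SEARCH TREES WITH DELETIONS

Claude

*Autonomous unpublished manuscript*

A key with two children is deleted from a binary search tree by putting its successor or its predecessor in its place. We show that if a fair coin makes this choice, then a random tree with $n$ keys keeps a height of order $\log n$ through any number of random deletions and insertions. We also determine, up to constant factors, how fast such updates repair a degenerate tree. The proofs follow the silhouette of the tree backward in time, along paths directed by the coin tosses.

**1. Introduction.** Suppose that $n$ independent keys, uniformly distributed on an interval, are stored one after the other in a binary search tree (BST). The height of the tree is then asymptotic to $4.311\ldots\log n$ [Devroye (1986)]. Now update the tree repeatedly, each time deleting a randomly chosen key and inserting a new random one. The standard deletion algorithm, due to Hibbard (1962), replaces the deleted key by its successor. Does the tree stay balanced?

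Knott (1975) discovered that such updates change the distribution of the tree. Exact analysis is hard already for three or four keys; see Jonassen and Knuth (1978) and Baeza-Yates (1989). In the simulations of Eppinger (1983), Hibbard's algorithm eventually made large trees worse, whereas using successor and predecessor equally often made them better. Culberson and Munro (1989, 1990) explained the first effect by viewing nodes as tags that wander over the keys. They proved an average depth of order $\sqrt n$ in a simplified model where each deleted key is reinserted. Panny (2010) gives the history.

For symmetric deletion, the logarithmic bound suggested by the experiments has remained a textbook problem; see Section 6.2.2 in Knuth (1998), Section 4.3 in Weiss (2014) and, for the height, Mount (2019). I know of no published sublinear bound on the height. The logarithmic bounds of Seidel and Aragon (1996) and Martínez and Roura (1998) concern different algorithms, which keep priorities or subtree sizes. Our main result is that symmetric deletion keeps the height of order $\log n$, uniformly in the number $m$ of updates. We also show that, for the worst initial shape, the expected height has exact order $\log n+n/\sqrt{1+m/n}$.

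We use the term *silhouette* of Grübel (2009) for the level of the external node regarded as a function on an interval. Its maximum is the height. For a growing tree, Grübel follows one path, directed by a zero-one sequence, and obtains a martingale by averaging over fair bits. Our paths are similar, but run with time reversed. Each deleted key then reappears and splits an external node, and the choice between successor and predecessor supplies the bit that directs the path. Averaging over the future again gives martingales, and these control the whole silhouette.

Section 2 states the results and Section 3 introduces the paths. Sections 4 and 5 show that a simplified version of the paths is diffusive. Section 6 deduces the bounds for the height, and Section 7 comments on scope and method.

We write $c,C$ for positive constants that may change from line to line. They may depend on an exponent $a$, but never on $n$ or $m$. The constants $A,A_0,A_1,A_2,C_1$ are absolute. We may always assume that $n$ is large.

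**2. Some notation for updates.** The keys lie in $(0,n)$ and cut this interval into $n+1$ *gaps*, which we identify with the external nodes. "Node" by itself means internal node, and we distinguish a node from the key that it holds. The silhouette at $x$ is the number of ancestors of the gap containing $x$, and the height $H(T)$ is its maximum. (Grübel indexes the external nodes by binary expansions instead, which gives the same maximum.)

A node with at most one child is *removed* by letting that child take its place. Suppose that the key $w$ is held by the node $\nu$. *Deletion with sign* $+$ is Hibbard's algorithm. If the right subtree of $\nu$ is empty, then $\nu$ is removed. Otherwise the successor of $w$ is copied into $\nu$ and its former node is removed. Deletion with sign $-$ is the mirror image. If either subtree of $\nu$ is empty, we also allow a *shortcut*, which removes $\nu$ regardless of the sign.

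Let $T_0$ be a BST on $n$ independent uniform keys. An *update* deletes a uniformly chosen key and then inserts an independent uniform key as a new leaf. The signs are independent of these choices. They are either independent fair coin tosses, or they alternate, starting with a fair coin toss. Let $T_m$ be the tree after $m$ updates.

The shape of $T_0$ and the use of shortcuts are arbitrary, and may even depend on future updates. Never taking a shortcut gives the symmetric algorithm discussed by Knuth (1998). Always taking it gives the usual textbook algorithm, in which the coin matters only for nodes with two children.

THEOREM 1. *For every $a>0$ there is a $C<\infty$ such that, for all $n\ge2$ and $m\ge0$, with probability at least $1-n^{-a}$, every gap of $T_m$ has at most $C\log n$ ancestors that are not nodes of $T_0$. In particular,*

$$P\bigl(H(T_m)>H(T_0)+C\log n\bigr)\le n^{-a}.$$

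*If $T_0$ is built by random insertions, then $\log_2(n+1)\le EH(T_m)\le C\log n$ for all $m$.*

THEOREM 2. *For all $n\ge2$ and $m\ge0$, and every initial shape,*

$$EH(T_m)\le C\Bigl(\log n+\frac{n}{\sqrt{1+m/n}}\Bigr).$$

*If $T_0$ has height $n$, then the reverse inequality holds with $c$ in place of $C$.*

**3. The silhouette in reversed time.** Perform the updates at the points of an independent Poisson process of rate $n$ for a fixed duration $\tau$, and then reverse the clock. *From now on, time $0$ refers to the final tree and time $\tau$ to $T_0$.* At each reversed update, the inserted key *vanishes*, so that two gaps merge. Then the deleted key *appears* and splits a gap.

A shortcut at a node with empty right (left) subtree is the same operation as deletion with sign $+$ (sign $-$). Every deletion is therefore a deletion without shortcut for some *effective sign*, which we take equal to the sign whenever possible. The *heir* of a deleted key is its neighbor in the direction of the effective sign. Here $0$ and $n$ count as neighbors.

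A *path* $(Y_t)_{0\le t\le\tau}$ starts in a gap at time $0$ and follows the mergers. When its gap is split, it takes the left part if the effective sign is $+$, and the right part otherwise.

A *trace* runs in the other direction, from some time $t\le\tau$ down to time $0$. It stays on a key until this key is deleted, and then steps to the heir. It stays forever at $0$ or $n$ if it gets there. A step is *regular* if sign and effective sign agree.

LEMMA 3. (a) *A trace crosses neither a path nor another trace.*

(b) *The keys held by a fixed node form part of a trace with regular steps only. The ancestor relation between two nodes does not change while both exist.*

(c) *Until it reaches $0$ or $n$, a trace started at time $t$ is on a key whose node exists at time $t$. At an irregular step, this node is removed.*

(d) *Let $\nu$ be an ancestor of $Y_0$ that does not exist at time $t$. Then, as long as $\nu$ exists, its key lies weakly between the two traces started at time $t$ from the endpoints of $Y_t$.*

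PROOF. A deleted key and its heir are adjacent and lie on the same side of every path. This gives (a).

A deletion removes the gap between the deleted key and its heir, together with the parent of this gap, and leaves all other ancestor relations intact. A node changes its key only from a deleted key to the heir, and never in a shortcut. This gives (b).

If the node under a trace is removed, then the trace continues on an ancestor of this node, or at $0$ or $n$. Nodes are created as leaves, so the ancestor exists at time $t$ too. Irregular steps are shortcuts, and (c) follows.

Finally, by the above description of a deletion, $\nu$ is an ancestor of $Y_u$ at all times $u$ at which it exists. It is created as a leaf, so its key is then an endpoint of $Y_u$. Now (a) and (b) give (d). □

To bound the silhouette, we therefore need to know how far traces move and how many long-lived nodes fit between two of them.

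**4. The free paths.** In reversed time, the keys are $n$ independent stationary particles, each jumping at rate 1 to a uniform position, and every appearance carries a sign. We call this the *key process*. We continue it for all $t\ge0$ and repeat it with period $n$ in space. It does not involve the tree or the shortcuts.

We also need the case $n=\infty$. Here keys appear on $\mathbb R$ according to a space-time Poisson process of rate 1, with independent fair signs and standard exponential lifetimes, and the process is stationary.

In all cases the law of the key process is invariant under shifts, and under spatial reflection combined with reversal of all signs. We write $(\mathcal F_t)$ for its filtration. In the alternating case the next sign is part of the state.

A *free path* moves through the gaps on the whole line as a path does, but obeys the signs instead of the effective signs. Its position $X_t$ is the midpoint of its gap, and $X^{z,t}$ denotes the free path started at time $t$ from the gap containing $z$. Free paths preserve their order and stay together once they meet. By symmetry,

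$$EX^{z,t}_u=z\qquad\text{for }u\ge t. \tag{1}$$

A regular step of a trace does not cross a free path.

An open interval $J$ is a *barrier* for the time interval $[t,t']$ if the closed gap of the free path started at time $t$ from the midpoint of $J$ stays in $J$ until time $t'$. This event depends only on the keys in $J$ during $[t,t']$. For $n=\infty$, such events are independent for disjoint intervals.

The semigroup $(P_t)$ of the key process satisfies

$$\|P_tf-Ef\|_2\le e^{-t}\|f\|_2. \tag{2}$$

For finite $n$ and independent signs, the generator is $\sum_i(\Pi_i-I)$, where the commuting projections $\Pi_i$ average over the $i$th particle. With alternating signs, the same formula holds on functions that are even in the sign. On odd functions the generator is $-\sum_i(\Pi_i+I)\le-n$. For $n=\infty$, (2) is equivalent to the Poincaré inequality for Poisson processes; see Last and Penrose (2018).

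LEMMA 4. *If $E_1,\ldots,E_k$ are determined by the key process on time intervals at mutual distance at least $g$, then*

$$P(E_1\cap\cdots\cap E_k)\le\prod_{i=1}^k\bigl(P(E_i)^{1/2}+e^{-g}\bigr).$$

PROOF. Let $Q_if$ be the conditional expectation of $1_{E_i}f(\text{final state})$ given the initial state of the $i$th interval. Then $\|Q_i\|\le1$ and $\|Q_i1\|_2^2\le P(E_i)$. By (2), $\|Q_iP_u\|\le P(E_i)^{1/2}+e^{-g}$ for $u\ge g$. The probability in question is the mean of a product of such operators applied to $1$. □

LEMMA 5. *Let $V$ be a union of intervals that are disjoint modulo $n$, of total length at most $n^{1/10}$, and fix a time interval of length $s\le n^{1/10}$. The key processes with parameters $n$ and $\infty$ can be coupled so that they agree on $V$ during this time interval with probability $1-O(n^{-1/2})$. Moreover, for every $a$ there is a $C_0$ such that, with probability $1-O(n^{-a})$, they differ there in at most $C_0$ keys.*

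PROOF. Record the visits of one particle to $V$ as a point process of positions and life spans. Its intensity has total mass $p=|V|(1+s)/n\le2n^{-4/5}$, and its $j$th factorial moment is $O(p^j)$. The process with parameter $\infty$ is a superposition of $n$ independent Poisson processes with this same intensity. Two point processes with equal intensities and second factorial moments $O(p^2)$ are at total variation distance $O(p^2)$.

Couple independently for each particle. The probability that $j$ or more couplings fail is $O((np^2)^j)$. The probability that one of the $2n$ processes has $j$ or more points is $O(np^j)$. This settles the case of independent signs.

For alternating signs, condition also on the motions of the particles that visit $V$. Except with probability $O(n^{-a})$, the jumps of the other particles form a Poisson process of rate at least $n/4$. Hence the sign of an appearance in $V$ is fair and independent of the earlier ones, up to an error $\exp(-cn^{1/10})$, unless it comes within time $n^{-9/10}$ of the previous appearance in $V$. In the Poisson model, $j$ or more such appearances occur with probability $O(n^{-3j/5})$. Each differing key adds at most two more. □

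We next show that free paths move and meet at all. The crude exponents will be improved in Section 5.

LEMMA 6. *Let $n=\infty$. As the integer $R$ tends to $\infty$, the probability that $(-R,R)$ is a barrier for $[0,R^{31}]$ tends to $0$.*

PROOF. Let $X=X^{0,0}$, $q=R^{30}$, $t_j=jR$ and $W_j=(X_{t_j}-2R,X_{t_j}+2R)$. Let $E_j$ be the event that the closed gap stays in $(-R,R)$ until $t_j$. Let $F_j$ be the event that its two endpoints at time $t_j$ outlive all other keys then present in $W_j$. Let $G$ be the event that, for all $j\le q$, no key in $(-5R,5R)$ lives through $[t_j,t_{j+1}]$. Then $P(G^c)=O(e^{-R/2})$.

For $j<q$, let $j'$ be the first $i>j$ for which $F_i$ occurs, or $q$ if that is smaller. Put $\Delta_j=X_{t_{j'}}-X_{t_j}$ if $E_j\cap F_j$ occurs and the closed gap stays in $W_j$ during $[t_j,t_{j'}]$. Otherwise put $\Delta_j=0$. The sum telescopes, except possibly for its last term, so $|\sum_j\Delta_j|\le4R$.

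Let $\Phi_j$ reflect all keys that appear after $t_j$ about $X_{t_j}$, reverse their signs, and exchange the residual lifetimes of the two endpoints. This map preserves the measure, the history up to $t_j$, and $F_j$. On $E_j\cap F_j$, the other keys present in $W_j$ at time $t_j$ are gone before the gap can reach them. Hence $\Phi_j$ reflects the motion of the gap until it leaves $W_j$.

On $E_j\cap F_j\cap G\cap\Phi_j^{-1}G$, the map $\Phi_j$ also preserves every $F_i$ with $t_i$ before this exit. Indeed, for $i<j$ the event is decided by time $t_j$, and for $i>j$ it involves only reflected keys. So $\Phi_j$ changes the sign of $\Delta_j$ and fixes $\Delta_i$ for $i<j$. It follows that $|E\Delta_i\Delta_j|\le8R^2P(G^c)$ for $i<j$, and thus

$$E\sum_j\Delta_j^2\le17R^2. \tag{3}$$

With probability $1-o(1)$ there are at most $10R$ keys in $(-3R,3R)$ at every $t_j$. Given $\mathcal F_{t_j}$, if this bound and $E_j$ hold, then $F_j$ occurs and is decided before $t_{j+1}$ with probability at least $cR^{-2}$. By comparison with a binomial variable, on $E_q$ at least $3qR^{-3}$ of the events $F_j$ occur, apart from an event of probability $o(1)$. At most $qR^{-4}$ of these indices have $j'-j>R^4$.

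Further, on $E_q\cap G$, the inequality $|X_{t_i}-X_{t_j}|\le R^{-10}$ with $i>j$ requires two keys in $(-R,R)$ at time $t_i$ that appeared after $t_j$ and whose midpoint is within $R^{-10}$ of $X_{t_j}$. This has probability $O(R^{-9})$. By Markov's inequality, with probability $1-o(1)$ it happens for at most $qR^{-4}$ pairs with $0<i-j\le R^4$.

Therefore $\sum_j\Delta_j^2\ge qR^{-23}=R^7$ on $E_q$, apart from an event of probability $o(1)$. Now (3) gives $P(E_q)\to0$. □

LEMMA 7. *Let $n=\infty$. For large integers $R$, the free paths $X^{-R,0}$ and $X^{R,0}$ meet by time $R^{31}$ with probability at least $R^{-100}$.*

PROOF. Let $\theta_-$ and $\theta_+$ be the first times at which the respective gaps contain $0$. They are determined by the negative and the positive keys, respectively, so they are independent and identically distributed. By Lemma 6 and symmetry, $P(\theta_\pm\le R^{31})\ge1/3$.

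Cut $[0,R^{31}]$ into $R^{97}$ pieces of length $\delta=R^{-66}$. By the Cauchy–Schwarz inequality, both times fall into the same piece with probability at least $R^{-97}/9$.

The probability that some piece contains three or more appearances or vanishings in $[-R,R]$ is $O(R^{97}(R\delta)^3)=O(R^{-98})$. The probability that $(-R,0)$ or $(0,R)$ is free of keys at some time up to $R^{31}$ is exponentially small. Outside these two events, $\theta_-$ and $\theta_+$ are vanishing times of keys in $(-R,R)$. If they lie in the same piece, then nothing else happens in $[-R,R]$ between them. At the later time, both paths are then in the gap containing $0$. □

**5. The martingales.** Let $N$ be a large scale parameter, let $N\le n\le\infty$, and put $\ell=\log^2N$ and $D=\lceil\ell^3\rceil$. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-a})$ for every $a$, uniformly in $n$. Polynomially many such events hold simultaneously w.o.p.

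Up to time $2N^3$, w.o.p. every gap meeting $[-N^6,N^6]$ has length at most $\ell$, and every unit interval there contains at most $\ell$ keys. This follows from stationarity and a union bound over the changes in this window. The gap of a free path grows only when an endpoint vanishes, which happens at rate 2. Hence, for a free path started in $[-N^5,N^5]$,

$$\text{w.o.p. its gap moves by less than }D/2\text{ in any time interval of length }\ell. \tag{4}$$

The same estimates bound the probability of a total displacement $w\ge N^7$ by $\exp(-c\sqrt w)$. All moments of the displacement are thus polynomial in $N$. Exceptional events therefore change the expectations below by $O(N^{-a})$, and w.o.p. the same is true of conditional expectations. We suppress these terms.

Let $X$ be a free path started at a deterministic time from a point of $[-N,N]$ that is known at that time. We average over the future and define

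$$M_t=E[X_{2N^3}\mid\mathcal F_t].$$

Fix a time $t\le\frac32N^3$, not before the start, and let $z^\pm=\lfloor X_t\rfloor\pm D$. By (4), w.o.p.

$$X_u^{z^-,t+\ell}\le X_u\le X_u^{z^+,t+\ell}\qquad\text{for all }u\ge t+\ell. \tag{5}$$

Suppose that $f_z$ is determined by the key process from time $t+\ell$ on and has polynomial $L^2$ norm. By (2), w.o.p. $E[f_z\mid\mathcal F_t]=Ef_z+O(N^{-a})$, simultaneously for polynomially many indices $z$. Given $\mathcal F_t$, we may therefore treat the outer paths in (5) as if they were started from deterministic points in a stationary key process. With (1), this gives

$$|M_t-X_t|\le2D\qquad\text{w.o.p.} \tag{6}$$

THEOREM 8. *There is a $\sigma\in(0,\infty)$ with the following property. Let $L=N^{1/1000}$ and $t\le N^3$. Let $X,X'$ be free paths as above, started by time $t$, and let $\Delta,\Delta'$ be the increments of their martingales over $[t,t+L]$. Then, w.o.p.,*

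$$|\Delta|\le L,\qquad E[\Delta^2\mid\mathcal F_t]=(\sigma^2+o(1))L,$$

*and $|E[\Delta\Delta'\mid\mathcal F_t]|\le L^{2/3}$ if the distance between $X_t$ and $X'_t$ modulo $n$ exceeds $L$.*

*Further, for $n=\infty$ and $b\ge1$, an interval of length $\lambda\sqrt b$ fails to be a barrier for $[0,b]$ with probability at most $C/\lambda^2$.*

PROOF. For $n=\infty$, let $v(b)=E(X_b^{0,0})^2$, and let $Z_b$ be the largest distance from $0$ that the gap reaches by time $b$. Doob's inequality, (4) and (6) give

$$EZ_b^2\le C(v(b)+D^2)\qquad\text{for }b\le N^3. \tag{7}$$

Let $N^{1/2000}\le b\le N^{1/20}$. By (7), an interval of length $C(\sqrt{v(b)}+D)$ is a barrier for $[0,b]$ with probability at least $1/2$. Place $\lceil\ell\rceil$ disjoint intervals of this kind on each side of $z$ and use Lemma 5. For every $n\ge N$ we find that, w.o.p., a free path started from $z$ stays within

$$R=C\ell\bigl(\sqrt{v(b)}+D\bigr)$$

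of $z$ for time $b$. The lemma applies since $R\le C\ell Db$ by (4).

Put $\xi^z=X^{z,t+\ell}_{t+\ell+b}-z$. Lemma 5 and (1) show that $E(\xi^z)^2=v(b)+O(1)$. They also show that $E\xi^z\xi^{z'}=O(1)$ if $z$ and $z'$ are more than $2R$ apart modulo $n$.

Now let $\Delta,\Delta'$ be the increments over $[t,t+\ell+b]$. By (5) and (6), w.o.p. $|\Delta|\le2R$ and $|\Delta-\xi^{z^-}|\le G+6D$, where

$$G=2D+\xi^{z^+}-\xi^{z^-}.$$

The variable $G$ is nonnegative and has conditional mean $2D$. Hence, w.o.p.,

$$E[\Delta^2\mid\mathcal F_t]=v(b)+O(RD),\qquad E[\Delta\Delta'\mid\mathcal F_t]=O(RD), \tag{8}$$

the latter if $X_t$ and $X'_t$ are more than $3R$ apart modulo $n$.

To identify the growth of $v$, take $n=\infty$ and $N=b^{20}$. Lemma 6 and (7) give $v(b)\ge b^{1/16}$ for large $b$, so $RD=O(b^{-1/40}v(b))$. Sum (8) over consecutive time intervals of length $b+\ell$, and use (4) and (6) for the remainder. This yields

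$$\frac{v(s)}s=\bigl(1+O(b^{-1/40})\bigr)\frac{v(b)}b\qquad\text{for }b^4\le s\le b^{16}.$$

Along a sequence $b_{j+1}=b_j^4$ with $b_0$ large, the errors are summable. Thus $v(s)/s$ converges to some $\sigma^2\in(0,\infty)$.

For general $N$ and $n$, take $b=L-\ell$ in (8). Then $R=O(\ell\sqrt L)$, and the first assertions follow. The last one follows from (7) with $N=b^{20}$ for large $b$, and by monotonicity for bounded $b$. □

From now on $n$ is finite. Let $S_b(I)$ be the number of keys in the interval $I$ at time $0$ for which the free paths from the two adjacent gaps have not met by time $b$.

THEOREM 9. *For $1\le b\le n^2$ and every interval $I$, we have $ES_b(I)\le C|I|/\sqrt b$.*

PROOF. We may assume that $b$ is large. Put $N=\sqrt b$. Start three free paths $X^1\le X^2\le X^3$ at time $0$ from $\mathcal F_0$-measurable points in a subinterval of $[0,N]$ of length $r$. Let $\theta$ be the first time that two of them meet. We claim that

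$$P(\theta>b)\le C(r^2+N^{1/4})/b. \tag{9}$$

Call an index $k<b/L$ *close* if two consecutive members of $X^1,X^2,X^3,X^1+n$ are distinct and within distance $L$ at time $kL$. Let $R=\lceil2L\rceil$. By (4), (5) and Lemmas 5 and 7, such a pair w.o.p. has conditional probability at least $R^{-100}/2$ of meeting within a further time $R^{32}$. Each pair has only one meeting time, so the expected number of close indices is $O(R^{132})$.

The martingales $U=M^2-M^1$ and $U'=M^3-M^2$ are nonnegative. Over $[kL,(k+1)L]$, the conditional drift of $UU'$ is the conditional mean of

$$\Delta^1\Delta^2+\Delta^2\Delta^3-\Delta^1\Delta^3-(\Delta^2)^2.$$

By Theorem 8, this drift is w.o.p. at most $5L^2$. If $\theta>kL$ and $k$ is not close, then it is w.o.p. at most $-\sigma^2L/2$. This includes the case $X^3_{kL}=X^1_{kL}+n$, where $\Delta^1\Delta^3\ge0$. Sum the drifts over the indices with $kL<\min(\theta,b)$. Since $UU'\ge0$, we obtain

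$$\frac{\sigma^2L}{2}\sum_{k<b/L}P(\theta>kL)\le(r+5D)^2+O(R^{134}),$$

which proves (9).

If $I$ is split into halves $I'$ and $I''$, then

$$(S_b(I)-1)^+=(S_b(I')-1)^++(S_b(I'')-1)^++1\{S_b(I')\ge1,\ S_b(I'')\ge1\}.$$

The last event says that the paths from the ends and the midpoint of $I$ are distinct at time $b$. Bisect $(0,N)$ until the pieces have length at most 1. By (9), the indicators have total expectation at most

$$\sum_{2^j<N}2^j\,C(4^{-j}N^2+N^{1/4})/N^2\le C.$$

In a final piece $I$, the variable $(S_b(I)-1)^+$ is at most the number of gaps whose path has met neither of the paths from the ends of $I$. W.o.p. there are at most $\ell$ candidates. By (9), the final pieces together contribute $O(\ell N^{5/4}/N^2)$. Hence $ES_b((0,N))\le C$, and shift invariance completes the proof. □

We also need barriers in large numbers. Call an interval *solid* for a time interval if it contains a key that is present throughout.

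LEMMA 10. *There is an $A_0$ such that the following holds for every $a$. Consider at most $a\log n$ consecutive time blocks in $[0,n^2]$, each of length $b\ge1$. Assign one of them to each of $j\le a\log n$ disjoint subintervals of $(0,n)$ of length $A_0\sqrt b$. Then the probability that no interval is a barrier for its block is at most $Ce^{-8j}$.*

*The same holds with "solid" in place of "a barrier" if the blocks have length at most $1$ and the intervals have length $A_0$.*

PROOF. Suppose first that $b\le n^{1/20}$. For large $A_0$, the intervals fail independently in the Poisson model, each with probability at most $e^{-8}/2$. This follows from Theorem 8 for barriers and is immediate for solid intervals. Apply Lemma 5 with exponent $8a$. Differing keys affect at most $C_0$ intervals, so the probability is at most

$$2^j(e^{-8}/2)^{j-C_0}+O(n^{-8a})\le Ce^{-8j}.$$

Now let $b>n^{1/20}$ and take $N=n$. Start a free path from the midpoint of the $i$th interval at the beginning of its block. Let $U_i$ be the sum of its martingale increments over $[kL,(k+1)L]$, for $kL$ in the block. We stop this sum at the first $kL$ at which the path is more than $A_0\sqrt b/4$ from the midpoint. By (4) and (6), w.o.p. $|U_i|\ge A_0\sqrt b/5$ whenever the interval is not a barrier.

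Paths that have not been stopped are more than $L$ apart modulo $n$. For fixed $\varepsilon_i\in\{-1,1\}$, Theorem 8 shows that $\sum_i\varepsilon_iU_i$ is the final value of a martingale that, w.o.p., has increments at most $r=jL$ and total conditional variance at most $v=2\sigma^2jb$.

By the inequality of Freedman (1975), a martingale started at $0$ with such bounds exceeds $x$ with probability at most $\exp(-x^2/(2v+2rx))$. Truncating the increments to enforce the first bound costs less than any power of $n$. Take $x=jA_0\sqrt b/5$ and sum over the $\varepsilon_i$. This gives $2^j\exp(-cA_0^2j)+O(n^{-8a})$, with an absolute constant $c$, which suffices for large $A_0$. □

**6. The height.** We return to the tree, with $\tau\le n^2$. In the next four lemmas, all time intervals lie in $[0,\tau]$ and $1\le k\le a\log n$. We say that a statement holds *at level $k$ on* a time interval if it holds on an event that

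- is determined by the key process on this time interval, and
- has probability at least $1-Ce^{-k}$.

The event must not depend on $T_0$ or on the shortcuts.

LEMMA 11. *Let $s\ge4k$ and let $I$ be an interval. At level $k$ on $[t,t+s]$, at most $C_1|I|\sqrt{k/s}$ nodes exist and have their keys in $I$ throughout $[t,t+s]$.*

PROOF. Choose $k$ subintervals of $[t,t+s]$ of length $b=s/(2k)\ge2$, at mutual distance at least $b$. By Lemma 3(b), nodes do not cross free paths. The number in question is therefore bounded by each of the $k$ corresponding time shifts of $S_b(I)$.

By Theorem 9, each of these exceeds $C_1|I|\sqrt{k/s}$ with probability at most $1/36$ if $C_1$ is large. By Lemma 4, all of them do so with probability at most $(1/6+e^{-2})^k\le e^{-k}$. □

We say that a trace *traverses* an interval if it passes from one side of it to the other, in either direction.

LEMMA 12. *Let $b\ge1$ and let $I$ have length $4kA_0\sqrt b$. At level $k$ on $[t,t+kb]$, every trace that traverses $I$ during this time makes more than $k$ irregular steps within $I$. If $b\le1$ and $I$ has length $4kA_0$, then at level $k$ no trace traverses $I$ during this time.*

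PROOF. We may assume that $I\subset(0,n)$. Cut $I$ into $4k$ equal strips and the time interval into $k$ blocks. There are at most $2^{5k+1}$ monotone assignments of blocks to strips, and at most $2^{4k}$ sets of strips. Apply Lemma 10 with $j=2k$. Except with probability $C2^{9k}e^{-16k}$, every monotone assignment makes more than $2k$ strips barriers.

Given a traversal, assign to each strip the block in which its far end is first reached. This assignment is monotone, and all but at most $k$ strips are traversed within their assigned block. So the trace crosses more than $k$ of the free paths that define the barriers. Each crossing is an irregular step within the respective strip.

For $b\le1$, use solid strips instead. These cannot be traversed during their block at all. □

Shortcuts can thus carry a trace across barriers, but each one uses up a node. We now show that there are too few old nodes for this to go far.

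LEMMA 13. *There is an integer $A$ such that the following holds. Let $s\ge Ak$ and let $I$ have length $A\sqrt{ks}$. At level $k$ on $[t,t+2s]$, no trace started at time $t+2s$ traverses $I$ during $[t,t+s]$.*

PROOF. Put $b=2s/(Ak)$ and $w=4AkA_0\sqrt b=4A_0\sqrt{2Aks}$. If $A\ge32A_0^2$, then $I$ contains an interval $I'$ of length $w$. Apply Lemma 12 on $[t,t+2s]$, with $Ak$ in place of $k$, to $I'$ and to the two adjacent intervals of length $w$. Apply Lemma 11 on $[t+s,t+2s]$ to the union $I''$ of these three intervals.

A trace that traverses $I'$ makes more than $Ak$ irregular steps within $I'$. By Lemma 3(c), these remove more than $Ak$ distinct nodes, all of which exist throughout $[t+s,t+2s]$. Nodes make only regular steps, so they cannot have traversed either adjacent interval. Their keys were therefore in $I''$ throughout $[t+s,t+2s]$. Lemma 11 now gives

$$Ak<3C_1w\sqrt{k/s}=12C_1A_0\sqrt{2A}\,k,$$

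which is false for large $A$. □

LEMMA 14. *Let $z\in\mathbb R$. At level $k$ on $[t,t+s]$, every trace started at time $t+s$ from a point $\le z$ stays below $z+A_1(\sqrt{ks}+k)$ down to time $t$. The mirror image of this statement also holds.*

PROOF. Let $u=t+s$, $s_j=2^{-j}s$ and $k_j=k+j$. Let $p$ be the largest $j\ge1$ with $s_j\ge Ak_j$, or $0$ if there is none. Then $s_p<2Ak_{p+1}$.

Starting at $z$ and going right, lay down consecutive intervals $I_{p+1},I_p,\ldots,I_1$, with

$$|I_{p+1}|=8AA_0k_{p+1},\qquad |I_j|=A\sqrt{k_js_j}\quad\text{for }j\le p.$$

By the second part of Lemma 12, the trace does not traverse $I_{p+1}$ during $[u-s_p,u]$. By Lemma 13, it does not traverse $I_j$ during $[u-2s_j,u-s_j]$, for $j=p,\ldots,1$. Hence it never passes $I_1$.

The exceptional probabilities sum to at most $\sum_jCe^{-k-j}$. Since $p\le\log_2(1+s)$, the lengths sum to at most $A_1(\sqrt{ks}+k)$. □

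We can now bound the whole silhouette. Ancestors are grouped by the order of magnitude of their age. Each group has an exponential tail, and distant groups are nearly independent.

THEOREM 15. *For every $a$ and $\tau\le n^2$ there is an event, determined by the key process and of probability at least $1-Cn^{-a}$, on which every gap at time $0$ has at most $C\log n$ ancestors that do not exist at time $\tau$.*

PROOF. Let $K=\lceil(a+2)\log n\rceil$ and $s_i=2^{-i}\tau$. Let $p$ be the largest $i\ge1$ with $s_i\ge8K$, or $0$ if there is none. Then $p\le3\log n$.

Fix $1\le i\le p$, $k\le K$ and a point $z$ of the grid $\sqrt{s_i}\,\mathbb Z\cap[0,n]$. Put $J=[z-\sqrt{s_i},z+\sqrt{s_i}]$ and $w=A_2\sqrt{ks_i}$, with $A_2$ large. Let $\Gamma_i(z,k)$ be the intersection of the following events:

- At time $2s_i$, both intervals of length $k$ adjacent to $J$ contain a key.
- The events of Lemma 14 on $[s_i/2,2s_i]$ occur, to the right of $z+\sqrt{s_i}+k$ and to the left of $z-\sqrt{s_i}-k$.
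- The event of Lemma 11 on $[s_i/2,s_i]$ occurs for $[z-w,z+w]$.

Suppose that $\Gamma_i(z,k)$ occurs and that $Y$ is a path for which $Y_{2s_i}$ meets $J$. Then the traces from the endpoints of $Y_{2s_i}$ stay in $[z-w,z+w]$ down to time $s_i/2$. By Lemma 3(a),

$$Y_{s_i}\subset[z-w,z+w]. \tag{10}$$

By Lemma 3(d) and Lemma 11,

$$\text{at most }Ck\text{ ancestors of }Y_0\text{ exist at time }s_i\text{ but not at time }2s_i. \tag{11}$$

Let $\kappa_i(z)$ be the least $k\le K$ for which $\Gamma_i(z,k)$ occurs, or $K+1$ if there is none. It is determined by the key process on $[s_i/2,2s_i]$, and $P(\kappa_i(z)>k)\le Ce^{-k}$. Except with probability $Cn^{-a}$, all these variables are at most $K$.

For $i$ in a fixed residue class modulo 3, the time intervals $[s_i/2,2s_i]$ are at mutual distance at least $K$. Apply Lemma 4 to each class and take the geometric mean of the three bounds. For deterministic $z_i$ and $k_i\le K$, this gives

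$$P\bigl(\kappa_i(z_i)=k_i\text{ for }i=1,\ldots,p\bigr)\le\prod_{i=1}^pCe^{-k_i/6}. \tag{12}$$

Given any path $Y$, choose grid points $z_i$ within $\sqrt{s_i}$ of $Y_{2s_i}$, and let $k_i=\kappa_i(z_i)$. There are at most $n+1$ possibilities for $z_1$. Since $2s_{i+1}=s_i$, (10) leaves at most $C\sqrt{k_i}$ possibilities for $z_{i+1}$ once $z_i$ and $k_i$ are known. By (12), the probability that some path has all $k_i\le K$ and $\sum_ik_i\ge\lambda\log n$ is at most

$$(n+1)\,n^{-\lambda/12}\Bigl(\sum_{k\ge1}C\sqrt k\,e^{-k/12}\Bigr)^p.$$

This is at most $n^{-a}$ for large $\lambda$. By (11), every gap then has at most $C\log n$ ancestors that exist at time $s_p$ but not at time $\tau$.

It remains to count the ancestors that do not exist at time $s_p$, where $s_p<16K$. Except with probability $Cn^{-a}$, all gaps at time $s_p$ have length at most $2K$, and the events of Lemma 14 on $[0,s_p]$ occur with $k=K$ for all integers $z\in[0,n]$. By Lemma 3(d), the remaining ancestors of any gap then have their keys at time $0$ in an interval of length $CK$. By the binomial tail bound, except with probability $Cn^{-a}$, every interval of this length contains $O(K)$ keys. □

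PROOF OF THEOREM 1. If $1\le m\le n^3$, take $\tau=m/n$. With probability at least $cn^{-3/2}$, exactly $m$ updates occur. Conditionally on this event, the final tree is distributed as $T_m$. Theorem 15, with $a+2$ in place of $a$, gives the first assertion.

If $m>n^3$, undo the updates that led to $T_m$ at the points of an independent Poisson process of rate $n$, and stop at time $\tau=n^2/2$. Except with probability $e^{-cm}$, fewer than $m$ updates have been undone. Theorem 15 allows any tree at time $\tau$, so it bounds the number of ancestors that do not exist at that time. By Lemma 11, with $I=(0,n)$ and $k$ a large multiple of $\log n$, only $O(\sqrt{\log n})$ nodes exist throughout $[0,\tau]$. The first assertion follows in this case too.

By Lemma 3(b), the ancestors of a gap that are nodes of $T_0$ lie on one branch of $T_0$, so there are at most $H(T_0)$ of them. Finally, $\log_2(n+1)\le H(T_m)\le n$ always holds, and $EH(T_0)=O(\log n)$ if $T_0$ is built by random insertions [Devroye (1986)]. □

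PROOF OF THEOREM 2. Let $V_m$ be the number of nodes of $T_0$ that belong to $T_m$. It is nonincreasing in $m$, and Theorem 1 gives $EH(T_m)\le C\log n+EV_m$.

The upper bound is trivial for $m<2n$. Otherwise, let $\tau=\min\{m/(2n),n^2\}$. Except with probability $e^{-cm}$, at most $m$ updates occur in a period of length $\tau$. The nodes that survive this period number at most $S_\tau((0,n))$. By Theorem 9, $EV_m\le Cn/\sqrt\tau+ne^{-cm}$, which proves the upper bound.

If $T_0$ has height $n$, then its surviving nodes stay on one branch, so $H(T_m)\ge V_m$. Let $\tau=2(1+m/n)$. Since $H(T_m)\ge\log_2(n+1)$, we may assume that $\tau\le n^2$. Except with probability $e^{-cn}$, at least $m$ updates occur in a period of length $\tau$.

Fix a large constant $k$, and place in $(0,n)$ as many disjoint intervals of length $C\sqrt\tau$ as possible, with $C$ large in terms of $k$. By Lemma 14, each of them has probability at least $1/2$ of containing, at time $\tau$, a key within $k$ of its midpoint whose trace stays in the interval down to time $0$. By Lemma 3(c), the interval then contains the key of a surviving node. Hence $EV_m\ge cn/\sqrt\tau-1$. Together with $H(T_m)\ge\log_2(n+1)$, this gives the lower bound. □

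**7. Remarks.** We end with two consequences, the sources of the methods, and what remains open.

(i) The exponent $a$ in Theorem 1 is arbitrary. So, with high probability, the bound $H(T_0)+C\log n$ holds for every tree in a run of polynomial length. By Theorem 2, the number of updates needed to bring the expected height of an arbitrary tree down to $O(\log n)$ is of order $n^3/\log^2n$. No rotations or balance information are involved.

(ii) The moving nodes of Section 3 are the tags of Culberson and Munro (1989, 1990). The relation between traces and paths is a form of the duality for coalescing systems on the line; see Arratia (1979). For walks in dynamic environments, preservation of order was exploited by Blondel, Hilário and Teixeira (2020). Baldasso, Hilário, Kious and Teixeira (2023) combined it with symmetry to bound fluctuations from below. Lemma 4 is the expander walk argument of Ajtai, Komlós and Szemerédi (1987). The product of two distances, used in Theorem 9, is the classical device for the collision time of three random walks.

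(iii) We have determined the order of the height, but not the constant. Our arguments do not show that $H(T_m)/\log n$ has a limit in the steady state. Nor do they decide whether the height is eventually smaller than that of a tree built by insertions alone, as Eppinger's data on the path length might suggest.
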